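\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[RH approach to dispersive estimates]{A Riemann-Hilbert approach to dispersive estimates for the cubic Schr\"odinger equation and for Verblunsky coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dispersive estimates predicted by the Born approximation hold for the full inverse scattering map. There are two main results. The first is that every $L^2$ solution of the defocusing cubic nonlinear Schr\"odinger equation on the line obeys the estimate $\|q(t)\|_\infty\le C|t|^{-1/2}\|q(0)\|_1$ of the free equation, as well as the $L^p$--$L^{p'}$ estimates and all the global Strichartz estimates. The constants are absolute, and no smallness, weights or smoothness are required. The second is a nonlinear van der Corput lemma for Verblunsky coefficients in Baxter's class $\ell^1$, and for their continuum analog. It gives decay at the linear rate for the Ablowitz-Ladik, Schur and modified KdV flows.
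\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction.}

Let $\alpha=(\alpha_n)_{n\in\Z}$ be a summable sequence in the open unit disc $\D$. The Szeg\H{o} recursion with Verblunsky coefficients $\alpha_n$ defines a scattering problem on the lattice, with a reflection coefficient $r$. In the same way, a decaying function $q$ on the line defines a scattering problem for a Dirac system (see Section \ref{background}). To first order, $r$ is a Fourier transform:
\begin{equation}\label{born}
r(z)\approx-\sum_n\overline{\alpha_n}\,e^{-inz},\qquad\text{respectively}\qquad r(z)\approx\int q(x)\,e^{-ixz}\,dx .
\end{equation}
This is the \textit{Born approximation}. A basic problem is to decide which properties of the inverse Fourier transform are shared by the \textit{inverse map} $\mathcal I$, which recovers $\alpha$ or $q$ from $r$.

Deift and \"Ostensson \cite{DO} studied this problem on $\Z_+$ by Riemann-Hilbert (RH) techniques. They gave a new proof of the inverse part of Baxter's theorem \cite{Bax,Sim}, which matches $\ell^1$ with the Wiener algebra, and they showed that the error in the Born approximation is of third order in the scale of Beurling algebras. Their arguments use the fact that the Borodin-Okounkov operator built from $r$ becomes small as $n\to\infty$.

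In the main application of $\mathcal I$, the solution of integrable equations, this smallness is lost. For example, the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
iq_t+q_{xx}=2|q|^2q,\qquad q(\cdot,0)=q_0,
\end{equation}
is solved by $q(t)=\mathcal I(e^{itV}r)$ with $V(z)=-z^2$. In the Born approximation, van der Corput's lemma bounds $q(t)$ by $C|t|^{-1/2}\|q_0\|_1$. But the higher Born terms are not negligible: the nonlinearity is of long range, and $q(t)$ is not asymptotic to a free wave. The $L^1$ norm is also invariant under the scaling $q\mapsto\kappa q(\kappa x,\kappa^2t)$ of \eqref{nls}, so that large data cannot be reduced to small data.

Our first result is that the linear estimates hold nevertheless, with constants that do not depend on the solution. Recall that \eqref{nls} is globally well posed in $L^2(\R)$ \cite{Tsu}.

\begin{theorem}\label{main}
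There is an absolute constant $C$ with the following property. Let $q$ be the solution of \eqref{nls} with $q_0\in L^2(\R)$. Then, for $t\neq0$,
\begin{equation}\label{disp}
\|q(t)\|_{\infty}\le C\,|t|^{-1/2}\,\|q_0\|_{1}.
\end{equation}
More generally, for $1\le p\le2$ and $1/p+1/p'=1$,
\begin{equation}\label{lp}
\|q(t)\|_{p'}\le\big(C\,|t|^{-1/2}\big)^{\frac2p-1}\,\|q_0\|_{p}.
\end{equation}
Moreover,
\begin{equation}\label{str}
\Big(\int_{-\infty}^{\infty}\|q(t)\|_\infty^4\,dt\Big)^{1/4}\le C\,\|q_0\|_2 .
\end{equation}
\end{theorem}

\textit{Remarks.} 1. By conservation of $\|q(t)\|_2$ and H\"older's inequality, \eqref{str} gives the Strichartz estimates in $L^a_tL^b_x(\R\times\R)$ for the whole range $2/a+1/b=1/2$, $4\le a\le\infty$.

2. For the focusing equation \eqref{disp} and \eqref{str} are false, because of solitons.

The long-time behavior of \eqref{nls} was found by Zakharov and Manakov \cite{ZM}. Using their steepest descent method \cite{DZ1}, Deift and Zhou \cite{DZ2} established it for all data with $q_0,\,q_0',\,xq_0\in L^2$. The weakest hypotheses known to us that give $t^{-1/2}$ decay for general classes of data require $(1+|x|)^sq_0\in L^2$ for some $s>1/2$; see \cite{HN} for small data and \cite{CP} for an RH argument. The constants there depend on the weighted norm. The global Strichartz estimate in $L^6_{t,x}$ for $L^2$ data is due to Ifrim and Tataru \cite{IT}, following an $H^1$ result of Planchon and Vega \cite{PV}. To our knowledge, \eqref{disp} and the endpoint estimate \eqref{str} are new even for small data. If one lets $t\to\infty$ in \eqref{lp} and uses the Zakharov-Manakov formula, one obtains the nonlinear Hausdorff-Young inequality with a constant uniform in $p$. That inequality was conjectured in \cite{MTT} and was recently proved by Suragan \cite{Sur}. Thus \eqref{lp} may be regarded as a finite-time strengthening of it.

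The second result concerns general phases $V$, and includes the lattice. We measure the size of the data by
\[
L=\sum_{n\in\Z}\artanh|\alpha_n|,\qquad\text{respectively}\qquad L=\|q\|_1 .
\]
On the lattice, $L<\infty$ is exactly Baxter's condition $\alpha\in\ell^1$.

\begin{theorem}\label{baxter}
Let $t\in\R$, $t\ne0$, and $m\ge2$.

(a) Let $V$ be a real trigonometric polynomial such that $V'',\dots,V^{(m)}$ have no common real zero. Let $\alpha,\wt\alpha$ be summable sequences in $\D$ whose reflection coefficients satisfy $\wt r=e^{itV}r$. Then
\[
\sup_n|\wt\alpha_n|\le C(V,L)\,L\,|t|^{-1/m}.
\]

(b) Let $V$ be a real polynomial of degree $m$, and let $q,\wt q$ be Schwartz functions with $\wt r=e^{itV}r$. Then $\|\wt q\|_\infty\le C(V,L)\,L\,|t|^{-1/m}$.

Here $L$ is the size of $\alpha$, respectively $q$, and $C(V,L)$ is nondecreasing in $L$.
\end{theorem}

The phases $V=2\cos z$, $2\sin z$ and $z^3$ correspond to the defocusing Ablowitz-Ladik equation, the Schur flow and the defocusing modified KdV equation:
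\begin{gather}
i\dot\alpha_n=(1-|\alpha_n|^2)(\alpha_{n+1}+\alpha_{n-1}),\qquad
\dot\alpha_n=(1-|\alpha_n|^2)(\alpha_{n+1}-\alpha_{n-1}),\label{al}\\
q_t+q_{xxx}=6|q|^2q_x.\notag
\end{gather}
In each case the solution is $O(|t|^{-1/3})$, with a constant that depends only on $L$. For asymptotics under stronger hypotheses on the data, see \cite{DZ1,Yam}, and for general phases see \cite{Do}. We do not know whether $C(V,L)$ can always be taken independent of $L$.

Both theorems start from an exact form of the Born approximation, in which the exponential $e^{i\theta(z)}$ of the linear theory is replaced by the derivative at $0$ of an automorphism of $\D$. Theorem \ref{baxter} then follows by opening thin lenses, in the spirit of \cite{DZ1}, but without a parametrix. For Theorem \ref{main} we have no control of the difference between the nonlinear and the linear phase. We use instead a cross-ratio $e^{i\varphi(z)}$ formed from the solutions of the RH problems at two times. For real $z$, the function $\varphi$ omits the half-lines $\re\varphi\in2\pi\Z$, $\im\varphi\neq0$, a picture reminiscent of the comb domains of Marchenko and Ostrovskii \cite{MO}. This forces $\varphi$ to be univalent on scales larger than $2\pi$. At infinity $\varphi\sim z^2$, which is the Koebe function of the half-plane, and the length-area method of Ahlfors \cite{Ahl} shows that the stationary region of $\varphi$ cannot be much larger than that of $z^2$.

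Section \ref{background} recalls the facts from scattering theory that we need, and Section \ref{representation} derives the exact representation. Theorem \ref{baxter} is proved in Section \ref{lenses}. Sections \ref{distortion}--\ref{conclusion} contain the proof of Theorem \ref{main}. Section \ref{examples} gives two examples concerning sharpness. The letter $C$ without arguments denotes absolute constants.

\section{Scattering theory and the Riemann-Hilbert solution.}\label{background}

Let $\HH$ be the open upper half-plane and $\T$ the unit circle, and put
\[
\sigma=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad Q(c)=\begin{pmatrix}0&c\\ \bar c&0\end{pmatrix}.
\]
An invertible matrix $G$ acts by $G(w)=(G_{11}w+G_{12})/(G_{21}w+G_{22})$, and $G'(w)$ denotes the derivative in $w$. Elements of $SU(1,1)$ act as automorphisms of $\D$. If $G\in SU(1,1)$ has operator norm $e^s$, then
\begin{equation}\label{cosh}
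\|G^{-1}\|=e^s,\qquad |G_{11}|=|G_{22}|=\cosh s,\qquad |G(0)|=\tanh s.
\end{equation}

\textit{The line.} For $q$ in the Schwartz class and $z\in\R$, let $S(x,z)\in SU(1,1)$ solve
\[
\partial_xS=\big(iz\sigma+Q(q(x))\big)S,\qquad e^{-ixz\sigma}S(x,z)\to I\quad(x\to-\infty).
\]

\textit{The lattice.} Put $c_n=-(\overline{\alpha_n}/|\alpha_n|)\artanh|\alpha_n|$, with $c_n=0$ if $\alpha_n=0$. Let $S$ solve
\[
S(n+1,z)=e^{iz\sigma}e^{Q(c_n)}S(n,z),\qquad
e^{Q(c_n)}=\frac1{\sqrt{1-|\alpha_n|^2}}\begin{pmatrix}1&-\overline{\alpha_n}\\-\alpha_n&1\end{pmatrix},
\]
with the same normalization at $-\infty$. This is the Szeg\H{o} recursion in the variable $e^{iz}$. On the lattice, $x$ will always be an integer.

In both cases the transition matrix and the reflection coefficient are
\[
T(z)=\lim_{x\to+\infty}e^{-ixz\sigma}S(x,z),\qquad r=T_{12}/T_{22}.
\]
Since $e^{iz\sigma}$ is unitary and $\|Q(c)\|=|c|$, we have
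\begin{equation}\label{norms}
\|S\|,\ \|ST^{-1}\|,\ \|T\|\le e^L .
\end{equation}
Let $Y(x,z)$ be the matrix whose first column is that of $ST^{-1}$ and whose second column is that of $S$. Up to a diagonal factor, this is the boundary value from $\HH$ of the solution of the RH problem with data $r$. Define functions $f,g,A,B$ of $(x,z)$ by
\begin{equation}\label{Y}
Y=F\begin{pmatrix}B&0\\0&A\end{pmatrix}e^{ixz\sigma},\qquad F=\begin{pmatrix}1&f\\g&1\end{pmatrix}.
\end{equation}
Thus, for real $z$,
\begin{equation}\label{fg}
f=S(0),\qquad \bar g=(ST^{-1})(0),
\end{equation}
where the matrices on the right act on the point $0\in\D$.

We use the following standard facts. See \cite{FT,DZ2} for the line and \cite{AL,Sim,TT} for the lattice.

\begin{itemize}
\item[(S1)] For fixed $x$, the functions $f,g,A,B$ extend to bounded continuous functions on $\overline\HH$, analytic in $\HH$. There $|f|,|g|$ are bounded away from $1$, and $A,B$ are bounded away from $0$.
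\item[(S2)] On the line these functions have bounded continuous $z$-derivatives on $\overline\HH$. As $z\to\infty$ in $\overline\HH$, we have $A,B\to1$ and
\[
f=iq(x)/z+O(z^{-2}),\qquad g=-i\overline{q(x)}/z+O(z^{-2}).
\]
On the lattice they are analytic functions of $e^{iz}\in\D$, and at $e^{iz}=0$ we have $f=0$, $g=\alpha_x$. (In fact $g$ is the Schur function with parameters $\alpha_x,\alpha_{x+1},\dots$)
\item[(S3)] $T_{22}$ is the outer function with modulus $(1-|r|^2)^{-1/2}$ which is positive at $i\infty$. Hence $\wt r=e^{itV}r$, with $tV$ real, implies $\wt T=e^{itV\sigma}Te^{-itV\sigma}$.
\item[(S4)] The flow \eqref{nls} preserves the Schwartz class, and $r(z,t)=e^{-itz^2}r(z,0)$.
\end{itemize}

By (S2) and Cauchy's theorem we have the reconstruction formulae
\begin{equation}\label{trace}
q(x)=\frac1{2\pi}\int_\R(f-\bar g)\,dz,\qquad -\overline{\alpha_x}=\frac1{2\pi}\int_0^{2\pi}(f-\bar g)\,dz .
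\end{equation}
We shall also need the bounds
\begin{equation}\label{apriori}
|f|,|g|\le\tanh L,\qquad |B/A|^{\pm1}\le\sup_\R\|T\|\qquad\text{on }\overline\HH.
\end{equation}
For real $z$ the first bound follows from \eqref{cosh}, \eqref{norms} and \eqref{fg}. For the second, write $\|S\|=e^s$ and $\|ST^{-1}\|=e^{s'}$. Then $|B/A|=\cosh s'/\cosh s$ and $|s-s'|\le\log\|T\|$. The maximum principle extends both bounds to $\overline\HH$.

\section{The inverse map as an oscillatory integral.}\label{representation}

Consider two potentials with $\wt r=e^{itV}r$. Objects attached to the second potential carry a tilde. We evaluate them at the point $x$, and those attached to the first potential at a variable point $y\in\R$.

On the line put $c(y)=q(y)$. On the lattice, for $n\le y<n+1$, put
\[
c(y)=c_n,\qquad S(y,z)=e^{(y-n)Q(c_n)}S(n,z),
\]
and define $f,g,A,B$ at $y$ by \eqref{Y}, with $e^{inz\sigma}$ as the last factor. Since $Y(y,z)$ is $Y(n,z)$ multiplied on the left by a constant element of $SU(1,1)$, property (S1) still holds. So do \eqref{norms} and \eqref{apriori}. In both cases $\int|c(y)|\,dy=L$.

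For real $z$ define
\begin{equation}\label{M}
M=\wt S(x,z)\,e^{itV(z)\sigma}\,S(y,z)^{-1}\in SU(1,1),\qquad k(x,y,z)=M'(0).
\end{equation}
Note that $|k|\le1$. Put $\theta(z)=(x-y)z+tV(z)$, with $y$ replaced by its integer part on the lattice. For zero potentials $k=e^{i\theta}$.

\begin{proposition}\label{rep}
For real $z$,
\begin{equation}\label{exact}
\wt f(x,z)-\overline{\wt g(x,z)}=\int_\R k(x,y,z)\,c(y)\,dy .
\end{equation}
Moreover,
\begin{equation}\label{factor}
M(w)=\wt F\big(\lambda\,F^{-1}(w)\big),\qquad \lambda=e^{i\theta}\,\frac{\wt B\,A}{\wt A\,B},
\end{equation}
and on $\overline\HH$ we have
\begin{equation}\label{lambda}
e^{-2L}\le|\lambda e^{-i\theta}|\le e^{2L}.
\end{equation}
\end{proposition}

\textit{Proof.} The vector field on $\D$ generated by $iz\sigma+Q(c)$ is $izw+c-\bar cw^2$, and its value at $w=0$ is $c$. Hence
\[
\partial_y\,M(0)=-k(x,y,z)\,c(y).
\]
On the lattice the same identity holds for $y\notin\Z$, and $M(0)$ is continuous at the integers because rotations fix $0$. As $y\to-\infty$, $M(0)$ tends to $\wt S(0)=\wt f$. As $y\to+\infty$, it tends to
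\[
(\wt Se^{itV\sigma}T^{-1})(0)=(\wt S\,\wt T^{-1})(0)=\overline{\wt g},
\]
by (S3) and \eqref{fg}. This proves \eqref{exact}.

Next, $S^{-1}Y$ consists of the first column of $T^{-1}$ and the second column of $I$. By (S3),
\[
\wt S^{-1}\wt Y=e^{itV\sigma}\,S^{-1}Y\,e^{-itV\sigma}.
\]
Therefore $M=\wt Ye^{itV\sigma}Y^{-1}$, which is \eqref{factor}. Finally, \eqref{lambda} follows from \eqref{apriori}, since $\|\wt T\|=\|T\|\le e^L$. $\Box$

\medskip
By \eqref{trace} and \eqref{exact}, our task is to estimate $\int k\,dz$. The following symmetry will be useful. For real $z$ we have $\overline{M(\bar w)}=1/M(1/w)$, and this automorphism is again of the form \eqref{factor}, after the substitution
\begin{equation}\label{sym}
f\leftrightarrow g,\qquad \wt f\leftrightarrow\wt g,\qquad \lambda\to1/\lambda,\qquad\theta\to-\theta,\qquad k\to\bar k .
\end{equation}

\section{Dispersion in Baxter's class.}\label{lenses}

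\begin{proposition}\label{lens}
Let $V$ and $m$ be as in Theorem \ref{baxter}. Let $J=[0,2\pi]$ on the lattice, and let $J$ be any bounded interval on the line. Then, for all $x$ and $y$,
\[
\Big|\int_Jk(x,y,z)\,dz\Big|\le C(V,L)\,|t|^{-1/m}.
\]
\end{proposition}

\textit{Proof.} By \eqref{factor}, $M$ is a scalar multiple of
\begin{equation}\label{entries}
\begin{pmatrix}\lambda-\wt fg&\wt f-\lambda f\\ \lambda\wt g-g&1-\lambda f\wt g\end{pmatrix}.
\end{equation}
This matrix has determinant $\lambda(1-fg)(1-\wt f\wt g)$. Hence
\begin{equation}\label{kh}
k=\frac{\lambda\,(1-\wt f\wt g)}{(1-fg)\,h^2},\qquad h=\frac{1-\lambda f\wt g}{1-fg}.
\end{equation}
The function $h$ is analytic in $\HH$. For real $z$, \eqref{entries} shows that $h=(1+fM_{21}/M_{22})^{-1}$. As $|M_{21}|<|M_{22}|$, we conclude that
\begin{equation}\label{half}
\re h\ge1/2\quad\text{on }\R.
\end{equation}

Cut $J$ at the real parts of all the complex zeros of $\theta'$. The number of resulting intervals is bounded in terms of $V$. Let $I=(a_1,a_2)$ be one of them. By \eqref{sym} we may suppose that $\theta'>0$ on $I$. Let $d(a)$ be the distance from $a\in I$ to $\{a_1,a_2\}$, and consider the triangles
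\[
\Delta_\epsilon=\{a+ib:\ a\in \bar I,\ 0\le b\le\epsilon\,d(a)\}.
\]
Factor $\theta'$ into terms $z-z_j$, or $\sin\frac12(z-z_j)$ on the lattice. This gives $|\theta''/\theta'|\le C(V)/d(a)$ at $z=a+ib$. Consequently there is $\epsilon_0=\epsilon_0(V)\in(0,1)$ such that $|\theta'(a+ib)/\theta'(a)-1|\le1/2$ in $\Delta_{\epsilon_0}$, and so
\begin{equation}\label{imtheta}
\im\theta(a+ib)\ge\tfrac12\,b\,\theta'(a)\ge0\quad\text{in }\Delta_{\epsilon_0}.
\end{equation}
By \eqref{apriori} and \eqref{lambda}, it follows that $|h|\le C(L)$ in $\Delta_{\epsilon_0}$.

The harmonic function
\[
\omega(z)=\frac{\arg(z-a_1)+\pi-\arg(z-a_2)}{\arctan\epsilon_0}
\]
is nonnegative, and it is at least $1$ on the two upper sides of $\Delta_{\epsilon_0}$. By \eqref{half} and the maximum principle, $\re h\ge\frac12-(C(L)+1)\,\omega$ in $\Delta_{\epsilon_0}$. In $\Delta_\epsilon$ we have $\omega\le2\epsilon/\arctan\epsilon_0$. We may therefore choose $\epsilon=\epsilon(V,L)<\epsilon_0$ so that $\re h\ge1/4$ in $\Delta_\epsilon$.

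Formula \eqref{kh} now continues $k$ analytically to $\Delta_\epsilon$, with $|k|\le C(L)e^{-\im\theta}$. Moving the integral to the upper sides of $\Delta_\epsilon$ and using \eqref{imtheta}, we obtain
\begin{equation}\label{lensint}
\Big|\int_Ik\,dz\Big|\le C(L)\int_Ie^{-\epsilon\,d(a)\,\theta'(a)/2}\,da .
\end{equation}
By the hypothesis on $V$ and the usual sublevel set estimate,
\[
|\{a\in I:\ \theta'(a)\le\eta\}|\le C(V)\,(\eta/|t|)^{1/(m-1)},\qquad\eta>0.
\]
Given $N>0$, put $\delta=(N/|t|)^{1/m}$. If $d(a)\theta'(a)\le N$, then $d(a)\le\delta$ or $\theta'(a)\le N/\delta$. The set of such $a$ thus has measure at most $C(V)(N/|t|)^{1/m}$. Integration in $N$ bounds \eqref{lensint} by $C(V,L)|t|^{-1/m}$. $\Box$

\medskip
\textit{Proof of Theorem \ref{baxter}.} Integrate \eqref{exact} over $J$ and apply Proposition \ref{lens}, recalling that $\int|c|=L$. On the line, let $J$ increase to $\R$. The result follows from \eqref{trace}. $\Box$

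\section{A distortion lemma.}\label{distortion}

This section is pure function theory. We write $\Log$ and $\Arg$ for the principal branches, with $\Arg0=0$. Put
\[
\mathcal S^\pm=\{\zeta:\ \re\zeta\in2\pi\Z,\ \pm\im\zeta>0\},\qquad\mathcal S=\mathcal S^+\cup\mathcal S^- .
\]
Note that $e^{i\zeta}\in(1,\infty)$ exactly when $\zeta\in\mathcal S^-$.

\begin{lemma}\label{key}
Let $\varphi$ be analytic in $\HH$ and $C^1$ on $\overline\HH$, and let $R_0>0$. Suppose that
\begin{itemize}
\item[(i)] $\varphi'(z)-2z$ is bounded;
\item[(ii)] $|\im\varphi(a)|\le1$ and $\operatorname{sgn}(a)\re\varphi'(a+ib)\ge1$ for real $a,b$ with $|a|\ge R_0$, $b\ge0$;
\item[(iii)] $\varphi(\R)\cap\mathcal S=\emptyset$;
\item[(iv)] $0\le\min_\R\re\varphi<2\pi$.
\end{itemize}
Then $\varphi$ takes every value in $\{\re\zeta<0\}$ exactly once. If $z_*\in\HH$ satisfies $\re\varphi(z_*)<0$, and $a_*=\re z_*$, then for all $R\ge\max(R_0,|a_*|)$
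\begin{equation}\label{keyest}
\Big|\int_{a_*}^R\Arg(1-e^{i\varphi})\,dz\Big|+\Big|\int_{-R}^{a_*}\Arg(1-e^{-i\varphi})\,dz\Big|\le C\,(1+|\varphi(z_*)|)^{1/2}.
\end{equation}
\end{lemma}

We stress that $C$ depends neither on $R_0$ nor on the bound in (i).

\medskip
\textit{Proof.} The function $\overline{\varphi(-\bar z)}$ satisfies the same hypotheses, and passing to it interchanges the two terms in \eqref{keyest}. So it is enough to estimate the first term.

\medskip
\textit{Step 1: Counting preimages.} By (i), $\varphi(z)=z^2+O(1+|z|)$. In particular $\varphi$ is proper on $\overline\HH$. The number of solutions of $\varphi(z)=\zeta$ in $\HH$, counted with multiplicity, is therefore locally constant on the complement of $\varphi(\R)$. For large negative $\zeta$ it equals $1$, by Rouch\'e's theorem on a large half-disc.

By (ii) and (iv), $\varphi(\R)$ lies in a half-strip $\Sigma=\{\re\zeta\ge0,\ |\im\zeta|\le h_0\}$. The set
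\[
\mathcal O=(\mathbb C\setminus\Sigma)\cup\mathcal S
\]
is connected, and by (iii) it does not meet $\varphi(\R)$. Hence \textit{every value in $\mathcal O$ is taken exactly once}. Let $\psi$ be the inverse function, which is analytic in a neighborhood of $\mathcal O$. The set $\mathcal O$ contains the open left half-plane, so the first assertion is proved.

\medskip
\textit{Step 2: Lifting circles.} Call $\rho>4\pi$ \textit{regular} if $\rho\notin2\pi\Z$ and $\varphi'\ne0$ on the compact set $\{z\in\overline\HH:|\varphi(z)|=\rho\}$. Almost every $\rho>4\pi$ is regular: there are only countably many critical points in $\HH$, and on $\R$ we apply Sard's theorem to $|\varphi|^2$.

Let $\rho$ be regular, and let $j\ge2$ be the integer part of $\rho/2\pi$. The circle $|\zeta|=\rho$ meets the line $\re\zeta=2\pi j$ at two points $\zeta_\pm\in\mathcal S^\pm$. Let $\beta$ be the closed arc of the circle which joins them and lies to the right of the line. We claim that \textit{$\beta$ has no lift to $\HH$ under $\varphi$}.

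Suppose that it has one. Take $h_1>\max(h_0,\rho)$. Let $\gamma$ be the boundary of the rectangle $[-1,2\pi j]\times[-h_1,h_1]$, with the segment $[\zeta_-,\zeta_+]$ replaced by $\beta$. The remainder of $\gamma$, including $\zeta_\pm$, lies in $\mathcal O$ and is lifted by $\psi$. The lift of $\beta$ must have the endpoints $\psi(\zeta_\pm)$. Thus $\gamma$ lifts to a Jordan curve $\gamma'\subset\HH$, and by the argument principle every value inside $\gamma$ is taken inside $\gamma'$.

On the other hand, $\re\varphi$ takes values on both sides of $2\pi$ on $\R$, by (iv). Hence there are points $z\in\HH$, arbitrarily close to $\R$ and so outside $\gamma'$, with $\re\varphi(z)=2\pi$ and $|\im\varphi(z)|<h_1$. As $\varphi$ is open, we may also arrange that $\im\varphi(z)\neq0$. Then $\varphi(z)$ belongs to $\mathcal S$ and lies inside $\gamma$, so it is taken twice. This contradicts Step 1 and proves the claim.

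Now start at $\psi(-\rho)$ and lift the circle in both directions, that is, follow the vector field $\mp i\varphi/\varphi'$. The speed is bounded, so each lift continues until it reaches $\R$. By the claim, the clockwise lift reaches $\R$ before its image arrives at $\zeta_-$. In particular,
\begin{equation}\label{avoid}
\text{the image of the clockwise lift does not meet }\mathcal S^-\cup2\pi\Z .
\end{equation}
Likewise the counterclockwise lift reaches $\R$ before its image arrives at $\zeta_+$. The two lifts form a simple arc $\mathcal C_\rho$ in $\HH$ with endpoints on $\R$, and
\begin{equation}\label{angle}
\frac1\rho\int_{\mathcal C_\rho}|\varphi'|\,|dz|\le2\pi+2\arccos(1-2\pi/\rho)\le\min\big(4\pi,\ 2\pi+C\rho^{-1/2}\big).
\end{equation}

Let $G_\rho$ be the bounded component of $\HH\setminus\mathcal C_\rho$. The curve $\psi((-\infty,0))$ comes from infinity and crosses $\mathcal C_\rho$ exactly once, transversally. Hence $\psi((-\rho,0))\subset G_\rho$. By connectedness,
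\begin{equation}\label{nested}
\psi(\{\re\zeta<0,\ |\zeta|<\rho\})\subset G_\rho,\qquad \mathcal C_{\rho_1}\cup G_{\rho_1}\subset G_\rho\quad\text{for regular }\rho_1<\rho .
\end{equation}

\medskip
\textit{Step 3: Length and area.} We show that for every regular $\rho_1$
\begin{equation}\label{diam}
\diam G_{\rho_1}\le C\sqrt{\rho_1}.
\end{equation}
Let $a$ be an endpoint of $\mathcal C_{\rho_1}$, and put
\[
\delta=\sup_{z\in G_{\rho_1}}|z-a|,\qquad\mu(z)=\frac1{\max(|z-a|,\ e^{-\pi}\delta)}.
\]
For regular $\rho>\rho_1$ we have $\int_{\mathcal C_\rho}\mu\,|dz|\ge\pi$. Indeed, by \eqref{nested} the arc $\mathcal C_\rho$ has its endpoints on opposite sides of $a$, and it reaches distance at least $\delta$ from $a$. If it avoids the disc $|z-a|<e^{-\pi}\delta$, the variation of $\arg(z-a)$ gives the bound. Otherwise the variation of $\log|z-a|$ gives it.

By the Cauchy-Schwarz inequality and \eqref{angle},
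\[
\int_{\mathcal C_\rho}\frac{\mu^2}{|\varphi'|}\,|dz|\ge\frac{\pi^2}{\rho\,(2\pi+C\rho^{-1/2})}\ge\frac\pi{2\rho}-\frac C{\rho^{3/2}} .
\]
Integrate over $\rho_1<\rho<\rho_2$ and use the coarea formula for $|\varphi|$. If $\rho_2$ is large enough, the set $\{|\varphi|\le\rho_2\}$ lies in the half-disc $|z-a|\le2\sqrt{\rho_2}$. Thus
\[
\frac\pi2\log\frac{\rho_2}{\rho_1}-C\le\iint_{\{|\varphi|\le\rho_2\}}\mu^2\le\frac\pi2+\pi\log\frac{2\sqrt{\rho_2}}{e^{-\pi}\delta}.
\]
The terms containing $\rho_2$ cancel. What remains is $\log\delta\le\frac12\log\rho_1+C$, which is \eqref{diam}.

\medskip
\textit{Step 4: Choice of a contour.} Put $\ell(\zeta)=\pi+\big|\log|1-e^{i\zeta}|\big|$, a locally square integrable function. By \eqref{nested} and \eqref{diam}, the arcs $\mathcal C_\rho$ with $\rho<6\pi$ lie in a set of area at most $C$. By \eqref{angle}, each of them covers its circle at most twice. The Cauchy-Schwarz inequality and the coarea formula give
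\[
\int_{4\pi}^{6\pi}\!\int_{\mathcal C_\rho}\ell(\varphi)\,|dz|\,d\rho\le\Big(2\iint_{|\zeta|<6\pi}\ell^2\Big)^{1/2}\Big(\int_{4\pi}^{6\pi}\!\int_{\mathcal C_\rho}\frac{|dz|}{|\varphi'|}\,d\rho\Big)^{1/2}\le C.
\]
Fix a regular $\rho\in(4\pi,6\pi)$ with $\int_{\mathcal C_\rho}\ell(\varphi)|dz|\le C$, and let $a_+\in\R$ be the endpoint of the clockwise lift. By \eqref{nested} and \eqref{diam},
\begin{equation}\label{holder}
|\psi(\zeta)-a_+|\le C(1+|\zeta|)^{1/2},\qquad\re\zeta<0 .
\end{equation}

Let $\Gamma$ be the simple arc which runs along $\mathcal C_\rho$ from $a_+$ to $\psi(\rho e^{3\pi i/4})$, and then follows $\psi(se^{3\pi i/4})$, $s\ge\rho$. On the second part, $|\psi'|\le C$ by \eqref{holder} and Cauchy's estimate, while $|e^{i\varphi}|=e^{-s/\sqrt2}$. Therefore
\begin{equation}\label{contour}
\int_\Gamma|\Log(1-e^{i\varphi})|\,|dz|\le C .
\end{equation}
By \eqref{avoid}, $\varphi(\Gamma)$ does not meet $\mathcal S^-\cup2\pi\Z$. Since $\varphi\sim z^2$, the arc $\Gamma$ tends to infinity with $\arg z\to3\pi/8$.

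\medskip
\textit{Step 5: Deformation.} Let $\Omega$ be the part of $\HH$ between $(a_+,\infty)$ and $\Gamma$. Then $\varphi$ omits $\mathcal S^-$ in $\Omega$. For if $z\in\Omega$ and $\varphi(z)\in\mathcal S^-$, the curve $\psi(\varphi(z)-is)$, $s\ge0$, starts at $z$ and cannot cross $\Gamma$. It therefore tends to infinity within $\Omega$, with $\im\varphi\to-\infty$. But all distant points of $\Omega$ have $\re z\ge R_0$, and there $\im\varphi\ge-1$ by (ii). This is a contradiction.

It follows that for $0<\kappa<1$ the function $\Log(1-\kappa e^{i\varphi})$ is analytic in $\Omega$ and continuous on $\overline\Omega$. Suppose that $R>a_+$. We deform $[a_+,R]$ into an initial part of $\Gamma$, followed by the vertical segment which descends to $R$ from the lowest point of $\Gamma$ above $R$. By (ii), $\im\varphi(R+ib)$ starts above $-1$ and increases at rate at least $1$. So the vertical segment contributes at most
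\[
\int_{-1}^\infty\ \sup_{\im\zeta=s}|\Log(1-e^{i\zeta})|\,ds\le C .
\]
Take imaginary parts and let $\kappa\uparrow1$. On $[a_+,R]$ we use bounded convergence, and on the compact part of $\Gamma$ the convergence is uniform. By \eqref{contour},
\[
\Big|\int_{a_+}^R\Arg(1-e^{i\varphi})\,dz\Big|\le C .
\]
Finally, $z_*=\psi(\varphi(z_*))$, so that $|a_*-a_+|\le C(1+|\varphi(z_*)|)^{1/2}$ by \eqref{holder}. Since $|\Arg|\le\pi$, this proves \eqref{keyest} when $R>a_+$. If $R\le a_+$, then $[a_*,R]\subset[a_*,a_+]$ and the trivial bound suffices. $\Box$

\section{A uniform estimate for the quadratic phase.}\label{uniform}

\begin{proposition}\label{kernel}
Let $q,\wt q$ be Schwartz functions with $\wt r=e^{itz^2}r$, $t\ne0$. Then, for all $x,y\in\R$,
\[
\limsup_{R\to\infty}\Big|\int_{-R}^Rk(x,y,z)\,dz\Big|\le C\,|t|^{-1/2}.
\]
\end{proposition}

\textit{Proof.} By \eqref{sym} we may suppose that $t>0$, and after replacing $z$ by $z/\sqrt t$ that $t=1$. By (S1) and (S2) we can write $\lambda=e^{i\varphi_0}$ on $\overline\HH$, where $\varphi_0'-2z$ is bounded and $\im\varphi_0(a)\to0$ as $a\to\pm\infty$.

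For $u,v\in\T$ and $z\in\overline\HH$ consider the cross-ratio
\begin{equation}\label{cross}
\Lambda_{u,v}(z)=\frac{\lambda\,F^{-1}(u)}{\wt F^{-1}(v)}=\lambda\,u\bar v\ \frac{(1-\bar uf)(1-v\wt g)}{(1-ug)(1-\bar v\wt f)} .
\end{equation}
Let $z$ be real, and put $e=M(u)\in\T$. By \eqref{factor}, $\Lambda_{u,v}=\wt F^{-1}(e)/\wt F^{-1}(v)$. The map $\wt F^{-1}(w)=(w-\wt f)/(1-\wt gw)$ sends $\D$ onto a bounded disc containing $0$. Each ray from $0$ meets the boundary of that disc only once. Hence
\begin{equation}\label{gate}
\text{for real $z$, if }\Lambda_{u,v}(z)>0,\text{ then $v=e$ and }\Lambda_{u,v}(z)=1 .
\end{equation}

\medskip
\textit{An averaging formula.} Let $du$, $dv$ denote normalized Lebesgue measure on $\T$. We claim that for real $z$
\begin{equation}\label{average}
k=-2i\iint\bar uv\,\Arg(1-\Lambda_{u,v})\,du\,dv=2i\iint\bar uv\,\Arg(1-\Lambda_{u,v}^{-1})\,du\,dv .
\end{equation}
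Indeed, a direct computation gives
\[
1-\Lambda_{u,v}=\frac{1-\bar ve}{1-\bar v\wt f}\cdot\frac{1-\wt f\wt g}{1-e\wt g},\qquad
1-\Lambda_{u,v}^{-1}=\frac{1-v\bar e}{1-v\wt g}\cdot\frac{1-\wt f\wt g}{1-\bar e\wt f}.
\]
By \eqref{gate}, the principal arguments of the left-hand sides are continuous in $v$ on the connected set $\T\setminus\{e\}$. So, up to terms independent of $v$, they are equal to
\[
\Arg(1-\bar ve)-\Arg(1-\bar v\wt f),\qquad\Arg(1-v\bar e)-\Arg(1-v\wt g).
\]
For $|w|\le1$ we have $\int v\Arg(1-\bar vw)\,dv=iw/2$. It follows that
\[
\int v\Arg(1-\Lambda_{u,v})\,dv=\frac i2\,(e-\wt f),\qquad\int v\Arg(1-\Lambda_{u,v}^{-1})\,dv=-\frac i2\,(e-\overline{\wt g}).
\]
Multiply by $\bar u$ and integrate. Since $\int\bar uM(u)\,du=M'(0)=k$, we obtain \eqref{average}.

\medskip
\textit{The phases.} Write $\Lambda_{u,v}=e^{i\varphi_{u,v}}$, where
\[
\varphi_{u,v}=\varphi_0+\tau_{u,v}-i\big[\Log(1-\bar uf)+\Log(1-v\wt g)-\Log(1-ug)-\Log(1-\bar v\wt f)\big]
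\]
and $\tau_{u,v}$ is the value of $\arg(u\bar v)$ for which $\min_\R\re\varphi_{u,v}\in[0,2\pi)$. Each $\varphi_{u,v}$ satisfies the hypotheses of Lemma \ref{key}. Condition (iii) is \eqref{gate}. Conditions (i) and (ii) follow from (S1) and (S2), and $R_0$ can be chosen independently of $u,v$.

Let $m_0=\min_\R\re\varphi_0$. Each of the four logarithms has imaginary part in $(-\pi/2,\pi/2)$. Hence $-2\pi<\tau_{u,v}+m_0<4\pi$, and
\begin{equation}\label{compare}
-4\pi<\re\varphi_{u,v}-(\re\varphi_0-m_0)<6\pi\quad\text{on }\overline\HH .
\end{equation}

\medskip
\textit{A common base point.} By Lemma \ref{key}, the preimage under $\varphi_{1,1}$ of the line $\re\zeta=-10\pi$ is a curve in $\HH$ along which $\im\varphi_{1,1}$ runs from $-\infty$ to $+\infty$. Since $\varphi_{1,1}-\varphi_0$ is bounded, this curve contains a point $z_*$ with $\im\varphi_0(z_*)=0$. Applying \eqref{compare} twice, we find that
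\[
-20\pi<\re\varphi_{u,v}(z_*)<0\quad\text{for all }u,v\in\T .
\]
Also, $\im\varphi_{u,v}(z_*)$ is a sum of four terms of the form $\pm\log|1-uw|$ or $\pm\log|1-vw|$, with $w\in\D$ independent of $u,v$. The integral of $\big|\log|1-uw|\big|$ over $u\in\T$ is bounded uniformly in $w\in\D$. Therefore
\begin{equation}\label{mean}
\iint|\varphi_{u,v}(z_*)|\,du\,dv\le C .
\end{equation}

Let $a_*=\re z_*$ and $R\ge\max(R_0,|a_*|)$. Use the first formula in \eqref{average} on $[a_*,R]$ and the second on $[-R,a_*]$. By Fubini's theorem, Lemma \ref{key} and \eqref{mean},
\[
\Big|\int_{-R}^Rk\,dz\Big|\le C\iint(1+|\varphi_{u,v}(z_*)|)^{1/2}\,du\,dv\le C .\qquad\Box
\]

\section{The dispersive and Strichartz estimates.}\label{conclusion}

Let $q$ be a Schwartz solution of \eqref{nls}, and let $S_t$ be the matrix $S$ for the potential $q(t)$. Put $\Psi_{x,t,z}=S_t(x,z)e^{-itz^2\sigma}$. By (S4), Section \ref{representation} applies to the pair $q(s)$, $\wt q=q(t)$, with $(s-t)z^2$ in place of $tV$. The matrix \eqref{M} is then $M=\Psi_{x,t,z}\Psi_{y,s,z}^{-1}$. We write $k_{t,s}(x,y,z)=M'(0)$.

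We shall factor this kernel through a Hilbert space, using the classical action of $SU(1,1)$ on the Bergman space \cite{Bar}. Give $\D$ normalized area measure $dA$. If $G_0$ and $G_1=M\circ G_0$ are automorphisms of $\D$, then a change of variables and the mean value property give
\begin{equation}\label{bergman}
\int_\D G_1'\,\overline{G_0'}\,dA=\int_\D M'\,dA=M'(0).
\end{equation}
For $\phi\in L^1\cap L^2(\R)$ define
\[
(W_t\phi)(z,w)=\frac1{\sqrt{2\pi}}\int_\R\phi(y)\,\overline{\Psi_{y,t,z}'(w)}\,dy,\qquad z\in\R,\ w\in\D .
\]
By \eqref{bergman}, for $\phi,\chi\in L^1\cap L^2$ and each real $z$,
\begin{equation}\label{gram}
\int_\D W_s\phi\ \overline{W_t\chi}\,dA=\frac1{2\pi}\iint k_{t,s}(x,y,z)\,\phi(y)\,\overline{\chi(x)}\,dy\,dx .
\end{equation}
The next lemma is a linear version of the nonlinear Plancherel identity (see \cite{FT,TT}), which is the case $\phi=q(t)$.

\begin{lemma}\label{isometry}
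$W_t$ extends to an isometry from $L^2(\R)$ into $L^2(\R\times\D)$.
\end{lemma}

\textit{Proof.} Fix $t$ and let $x>y$. For $s=t$, the map $M$ is the flow from $y$ to $x$ of the Riccati equation $w_\xi=izw+q-\bar qw^2$. Let $w(\xi,z)$ be the solution with $w(y,z)=0$. Differentiating the flow with respect to the initial value, we get
\[
k_{t,t}(x,y,z)=\exp\Big(iz(x-y)-2\int_y^x\overline{q(\xi,t)}\,w(\xi,z)\,d\xi\Big).
\]
For $z\in\overline\HH$ the forward flow maps $\D$ into itself. So $|w|<1$, and $k_{t,t}$ is a bounded analytic function of $z\in\HH$. At $z=i/\epsilon$, Duhamel's formula gives $|w|\le2\epsilon\|q(t)\|_\infty$. By the Poisson formula, as $\epsilon\downarrow0$,
\[
\frac1{2\pi}\int_\R\frac{k_{t,t}(x,y,z)}{1+\epsilon^2z^2}\,dz=\frac1{2\epsilon}\,e^{-|x-y|/\epsilon}\,\big(1+O(\epsilon)\big),
\]
uniformly in $x>y$. The same holds for $x<y$, because $k_{t,t}$ is Hermitian in $(x,y)$ by \eqref{bergman}. The right-hand side is an approximate identity, so \eqref{gram} yields
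\[
\int_\R\int_\D\frac{|W_t\phi|^2}{1+\epsilon^2z^2}\,dA\,dz\longrightarrow\|\phi\|_2^2 .
\]
The lemma follows by monotone convergence. $\Box$

\medskip
\textit{Proof of Theorem \ref{main}.} Suppose first that $q_0$ is a Schwartz function. Put
\[
U(t,s)=W_t^*W_s,\qquad K_R(x,y)=\frac1{2\pi}\int_{-R}^Rk_{t,s}(x,y,z)\,dz .
\]
The linear operator $U(t,s)$ depends on the solution $q$. By Lemma \ref{isometry} it is a contraction on $L^2$. By \eqref{gram}, for $\phi,\chi\in L^1\cap L^2$,
\begin{equation}\label{weak}
\big(U(t,s)\phi,\chi\big)=\lim_{R\to\infty}\iint K_R(x,y)\,\phi(y)\,\overline{\chi(x)}\,dy\,dx .
\end{equation}

Fix $s\ne t$. Proposition \ref{lens} bounds $K_R(x,y)$ uniformly in $x,y,R$, by a constant that depends on $q$, $s$ and $t$. This justifies the use of Fatou's lemma for the upper limit in \eqref{weak}, and Proposition \ref{kernel} gives
\begin{equation}\label{U}
\|U(t,s)\phi\|_\infty\le C\,|t-s|^{-1/2}\,\|\phi\|_1
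\end{equation}
with an absolute constant. Next take $\phi=q(s)$. By \eqref{exact} and \eqref{trace}, the integral $\int K_R(x,y)q(y,s)\,dy$ converges to $q(x,t)$, and it does so boundedly. Hence
\begin{equation}\label{flow}
q(t)=U(t,s)\,q(s).
\end{equation}
Estimate \eqref{disp} follows from \eqref{U} and \eqref{flow}. Estimate \eqref{lp} follows by applying the Riesz-Thorin theorem to $U(t,0)$.

For \eqref{str} we use the abstract Strichartz theorem \cite[Theorem 1.2]{KT}, in the following case. If operators $P(t)$ from a Hilbert space to $L^2$ satisfy $\|P(t)\|\le1$ and $\|P(t)P(s)^*\|_{L^1\to L^\infty}\le C_0|t-s|^{-1/2}$, then $\|P(t)h\|_{L^4_tL^\infty_x}\le C(C_0)\|h\|$. We take $P(t)=W_t^*$ and $h=W_0q_0$. Then $P(t)h=q(t)$ by \eqref{flow}, and $\|h\|=\|q_0\|_2$. This proves \eqref{str}.

Finally, let $q_0\in L^2\cap L^p$, where $1\le p\le2$. Approximate $q_0$ in both norms by Schwartz functions. By \cite{Tsu}, the corresponding solutions converge to $q(t)$ in $L^2$ for every $t$. The norms $\|\cdot\|_{p'}$ are lower semicontinuous under $L^2$ convergence, so \eqref{disp} and \eqref{lp} pass to the limit. So does \eqref{str}, by Fatou's lemma in $t$. $\Box$

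\section{Two examples.}\label{examples}

\textit{Example 1 (Weak potentials).} Replace the data by $\epsilon q_0$ or $\epsilon\alpha$, divide by $\epsilon$, and let $\epsilon\to0$. Theorems \ref{main} and \ref{baxter} become the corresponding estimates for the linearized flows. Thus the powers of $t$ obtained for \eqref{nls}, for the flows \eqref{al} and for modified KdV cannot be improved. The best constant in \eqref{disp} is at least the free constant $(4\pi)^{-1/2}$. Our proof does not decide whether the two are equal.

\medskip
\textit{Example 2 (A single Verblunsky coefficient).} In Theorem \ref{baxter}(a), the quantity $L$ cannot be replaced by $\sum|\alpha_n|$. Consider the Schur flow with $\alpha_{-1}(0)=-1+\epsilon$ and all other coefficients initially zero. For $\epsilon=0$ the lattice decouples, and $(\alpha_n(t))_{n\ge0}$ are the Verblunsky coefficients of the weight $e^{2t\cos\vartheta}$ (see \cite{Gol}). In particular,
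\[
\alpha_0(t)=\frac{\int_0^{2\pi}\cos\vartheta\ e^{2t\cos\vartheta}\,d\vartheta}{\int_0^{2\pi}e^{2t\cos\vartheta}\,d\vartheta}\longrightarrow1\qquad(t\to\infty).
\]
The flow depends continuously on the data in $\ell^\infty$. So for every large $t$ there is an $\epsilon>0$ for which $\alpha_0(t)>1/2$, although $\sum|\alpha_n(0)|<1$.

\end{document}
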